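\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Spinc}{\mathrm{Spin}^c}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\sys}{sys}

\begin{document}
\title[Scalar curvature and the two-systole]{Scalar curvature and the two-systole in dimensions four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed, oriented three-manifold with scalar curvature $R\geq 1$ and $b_2>0$ contains a homologically nontrivial surface of area at most $8\pi$. We show that no bound of this kind holds on $\CP^2$, on $S^2\times S^2$, or on any simply connected manifold of dimension $n\geq5$ that admits positive scalar curvature: each of these carries metrics with $R>1$ and arbitrarily large two-systole. For free abelian fundamental groups, under a standard condition on $w_2$, we prove the same whenever all $(n-2)$-fold products of one-dimensional cohomology classes vanish. In dimensions $5$, $6$ and $7$ this determines the optimal constant in the systolic inequality, which is always $8\pi$ or $\infty$.
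\end{abstract}

\maketitle

\section{Introduction}

A recurring theme in the study of scalar curvature is that a positive lower bound should force a manifold to be small in two of its dimensions. For distances, this expectation is Gromov's conjecture on Urysohn width \cite{Gr}, of which a proof has recently appeared \cite{OAI}. For areas, the model result comes from the minimal surface method of Schoen and Yau: in a three-manifold with $R\geq 1$, a two-sided stable minimal sphere has area at most $8\pi$. The resulting systolic inequality and its equality case were studied by Bray, Brendle and Neves \cite{BBN}.

Stern \cite{St19} and Bray--Stern \cite{BS} traced such estimates to a formula for harmonic one-forms. If $u:N^3\to S^1$ is a nonconstant harmonic map, with Neumann condition on the boundary, its level sets $\Sigma_\theta$ satisfy
\begin{equation}\label{bs.eq}
\int_{S^1}\Big(\int_{\Sigma_\theta}\tfrac12\big(|du|^{-2}|\nabla^2u|^2+R\big)+\int_{\partial\Sigma_\theta}H\Big)\leq 2\pi\int_{S^1}\chi(\Sigma_\theta).
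\end{equation}
In negative curvature, \eqref{bs.eq} leads to the Kronheimer--Mrowka description of the Thurston norm \cite{KM}. In positive curvature it bounds the systole. For a closed, oriented Riemannian manifold $(M^n,g)$, let $\sys_2(M,g)$ be the infimum of the areas of integral $2$-cycles that are nonzero in $H_2(M;\Q)$, with $\inf\varnothing=\infty$. If $M$ admits positive scalar curvature, put
\[
\kappa(M):=\sup\{(\min R_g)\cdot\sys_2(M,g)\mid R_g>0\}.
\]
Then \eqref{bs.eq} gives $\kappa(M)\leq 8\pi$ when $n=3$ and $b_2(M)>0$.

It is natural to ask how much of this survives in higher dimensions. Zhu \cite{Zhu} proved the bound $8\pi$ for $S^2\times T^{n-2}$ with $n\leq 7$, by slicing along $n-2$ one-dimensional classes; see also \cite{GZ}. The basic simply connected example, $S^2\times S^2$, was taken up by Richard \cite{Ri}, who bounded the systole for metrics that are sufficiently stretched. There is other evidence for a general bound. On $\CP^m$, a K\"ahler metric with $R\geq1$ gives a line area at most $4\pi m(m+1)$, since its total scalar curvature is determined by its class. Also, twisted Dirac operators bound the \emph{stable} two-systole, in which real cycles are allowed; see \cite{Ori}, and recent work of Stryker and of Cecchini, Hirsch and Zeidler.

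In this paper we show that the systole itself obeys no such bound. We begin with dimension four, where we know of no earlier example with $b_2>0$ and $\kappa=\infty$.

\begin{theorem}\label{four.thm}
Let $M$ be $\CP^2$, $S^2\times S^2$, or a connected sum of copies of $\CP^2$, $\overline{\CP}{}^2$ and $S^2\times S^2$. For every $A>0$ there is a metric $g$ on $M$ with
\[
R_g>1\qquad\text{and}\qquad \sys_2(M,g)>A.
\]
\end{theorem}

\begin{remark}
By the theorems of Lichnerowicz, Donaldson and Freedman, a closed, simply connected four-manifold of positive scalar curvature is homeomorphic to $S^4$ or to one of these manifolds.
\end{remark}

In higher dimensions the phenomenon is universal among simply connected manifolds.

\begin{theorem}\label{sc.thm}
Let $M$ be a closed, simply connected manifold of dimension $n\geq 5$ that admits a metric of positive scalar curvature. For every $A>0$ there is a metric $g$ on $M$ with $R_g>1$ and $\sys_2(M,g)>A$.
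\end{theorem}

This applies to every $\CP^m$ and $(S^2)^m$ with $m\geq3$, and to all Fano manifolds of complex dimension at least three. It is the special case $\pi_1=0$ of our last result, which says that for free abelian fundamental groups, slicing along one-forms is the only source of a systolic inequality.

\begin{theorem}\label{main.thm}
Let $M$ be a closed, connected, oriented manifold of dimension $n\geq5$ that admits positive scalar curvature and has free abelian fundamental group. Assume that $M$ is spin, or that its universal cover is not spin.
\begin{enumerate}
\item[(a)] If $\alpha_1\cup\dots\cup\alpha_{n-2}=0$ for all $\alpha_1,\dots,\alpha_{n-2}\in H^1(M;\Q)$, then $\kappa(M)=\infty$.
\item[(b)] If some such product is nonzero and $n\leq7$, then $\kappa(M)=8\pi$.
\end{enumerate}
\end{theorem}

\begin{remark}
The upper bound in (b) is Zhu's argument, and the restriction $n\leq 7$ comes from the regularity of minimal hypersurfaces. Our systole ignores torsion classes, so it is the usual integral systole when $H_2(M;\Z)$ is torsion-free. We make no claim about $\Z/2$ coefficients.
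\end{remark}

The examples rest on the following observation. In \cite{BS}, a three-manifold is cut along spheres, and those spheres carry the small homology classes. A four-manifold can instead be cut along lens spaces, which have positive curvature and no second homology. If the lens spaces are stretched into long necks, a surface of bounded area splits into closed surfaces lying in the individual pieces. As pieces we use weighted projective planes $\PP(1,a,b)$ with their singular points removed. These have $R>1$, while the generating line bundle has curvature of size $1/\min\{a,b\}$. Away from the singular points its degree on a closed surface is an integer, so every essential surface there is large.

We assemble these pieces in two ways. One uses the degenerations of $\CP^2$ found by Manetti \cite{Man} and Hacking--Prokhorov \cite{HP}. The other preserves a torus action, and so can be carried out in families. The families supply enough generators to run the bordism method of Gromov--Lawson \cite{GL} and Stolz \cite{Sto92} while keeping track of the systole. Our results may be compared with systolic freedom in the sense of Gromov, Babenko, Katz and Suciu \cite{BKS,KS}, where the normalization is by volume rather than by curvature.

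\section{Necks, surgeries and fiber bundles}\label{tools.sec}

In this section we collect the operations that preserve a lower bound on the systole. Manifolds are compact and oriented, and may be disconnected. For a subgroup $\Lambda\subset H^2(W;\Z)$, let $\sys(W,g;\Lambda)$ be the infimum of the masses of integral $2$-cycles on which some element of $\Lambda$ is nonzero. Taking $\Lambda=H^2(W;\Z)$ gives $\sys_2$.

If $\Lambda$ is generated by classes represented by closed forms of comass at most $\delta$, then $\sys(W,g;\Lambda)\geq 1/\delta$, because the periods are integers. In particular the systole is always positive. If $\pi:W\to W'$ is $1$-Lipschitz, then
\begin{equation}\label{lip.eq}
\sys(W,g;\pi^*\Lambda')\geq \sys(W',g';\Lambda').
\end{equation}

We call a metric on $(W,\Lambda)$ \emph{$A$-large} if it is a product near $\partial W$, has $R>1$, and satisfies $\sys(W,g;\Lambda)>A$. We call the pair $A$-large if it has such a metric. When $\Lambda$ is not mentioned, it is all of $H^2(W;\Z)$.

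We will use the standard collar construction. If $h_t$, $t\in[0,1]$, is a path of metrics with $R>1$ that is constant near its ends, then $dt^2+h_{t/L}$ has $R>1$ for large $L$. It has the following consequence.

\smallskip
\noindent$(*)$ \emph{If $W$ has a metric with $R>0$ that is a product near $\partial W$, and the boundary metric $h$ has $R_h>1$, then $W$ has such a metric with $R>1$ and the same boundary metric.}
\smallskip

\noindent Indeed, one shrinks $W$ until $R>1$ and attaches a collar along which the boundary is scaled back up to $h$.

\begin{lemma}\label{neck.lem}
Let the closed manifold $M$ be obtained from $W$ by identifying boundary components in pairs by isometries, and let $\Lambda\subset H^2(M;\Z)$. If the metric on $(W,\Lambda|_W)$ is $A$-large, then $(M,\Lambda)$ is $A$-large.
\end{lemma}

\begin{proof}
Let $Y\subset M$ be the image of $\partial W$, and insert a product neck $Y\times[0,L]$. The resulting metric has $R>1$. Fix $A'$ with $A<A'<\sys(W;\Lambda|_W)$, and let $\Sigma$ be an integral $2$-cycle of mass less than $A'$. Some slice $\gamma$ of $\Sigma$ by $Y\times\{t\}$ is an integral $1$-cycle of mass at most $A'/L$. For large $L$, the isoperimetric inequality in $Y$ \cite{FF} gives an integral current $Q$ in $Y\times\{t\}$ with $\partial Q=\gamma$ and mass at most $CA'/L$, where $C$ depends only on $Y$.

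Cut $\Sigma$ along $\gamma$, close up the two sides with $\pm Q$, and project the two parts of the neck to $\partial W$. We obtain a cycle in $W$, homologous to $\Sigma$ in $M$, of mass at most $A'+2CA'/L$. For large $L$ this is less than $\sys(W;\Lambda|_W)$, so $\Lambda$ vanishes on $\Sigma$. Hence the systole is at least $A'$.
\end{proof}

Next we recall the Gromov--Lawson construction \cite{GL}, in the form that preserves a strict lower bound on $R$ (see \cite{BD,EF}).

\begin{lemma}\label{gl.lem}
Let $R_g>1$ on $M$, let $S\subset M$ be a closed submanifold of codimension $q\geq3$, and let $U_\epsilon$ be its open $\epsilon$-neighborhood. There are arbitrarily small $\epsilon$ for which $M\setminus U_\epsilon$ has a metric $\hat g$ with the following properties.
\begin{enumerate}
\item[(i)] $R_{\hat g}>1$, and $\hat g=g$ outside a prescribed neighborhood of $S$. Near $\partial U_\epsilon$, the metric $\hat g$ is a product, with boundary metric $g|_{\partial U_\epsilon}$.
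\item[(ii)] There is a smooth $1$-Lipschitz map $(M\setminus U_\epsilon,\hat g)\to(M\setminus U_\epsilon,g)$ homotopic to the identity.
\item[(iii)] If $S=S^p$ has trivialized normal bundle, then $g|_{\partial U_\epsilon}$ extends to a metric with $R>1$ on $D^{p+1}\times S^{q-1}$ that is a product near the boundary.
\end{enumerate}
The metric and the map in {\rm(i)} and {\rm(ii)} are equivariant under isometries preserving $S$.
\end{lemma}

\begin{proof}
The metric $\hat g$ is induced on the hypersurface $\{(x,t):(d(x,S),t)\in\gamma\}$ of $M\times\R$. Here $\gamma$ is a curve in the $(r,t)$-plane that starts along the $r$-axis and ends on the line $r=\epsilon$. Projection to $M$ gives (ii), and equivariance is clear. If $\gamma$ has turned through the angle $\vartheta$ and has curvature $k\geq0$, the Gauss equation gives, for small $r$,
\[
R_{\hat g}\geq R_g+r^{-2}\sin^2\vartheta-Cr^{-1}k\sin\vartheta .
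\]
A sufficiently slight initial bend keeps $R_{\hat g}>1$. After it, one can turn to $\vartheta=\pi/2$ at a positive radius with $k\leq \sin\vartheta/(Cr)$. This gives (i). The extension in (iii), with $R>0$, is the remaining step in \cite{GL}, and $(*)$ improves it to $R>1$.
\end{proof}

\begin{lemma}\label{surg.lem}
Let $M'$ be obtained from the closed manifold $M$ by a surgery of codimension at least three, and let $\Lambda$ be a subgroup of $H^2$ of the trace. If $(M,\Lambda|_M)$ is $A$-large, then so is $(M',\Lambda|_{M'})$.
\end{lemma}

\begin{proof}
Write $M'=(M\setminus U_\epsilon)\cup(D^{p+1}\times S^{q-1})$, with the metrics of Lemma \ref{gl.lem}. The first piece is $A$-large by \eqref{lip.eq}. The group $\Lambda$ restricts to zero on the second, which lies in the contractible handle of the trace. Now apply Lemma \ref{neck.lem}.
\end{proof}

Finally we consider bundles. Suppose a compact Lie group $G$ acts isometrically on $F$. Given a principal $G$-bundle over a closed manifold $Z$, write $\pi:F_Z\to Z$ for the associated bundle. Fix a principal connection and a metric $g_Z$. Let $g_\lambda$ be the metric on $F_Z$ with totally geodesic fibers isometric to $F$ for which $\pi$ is a Riemannian submersion onto $(Z,\lambda^2g_Z)$.

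\begin{lemma}\label{bundle.lem}
Suppose that $F$ has $R>1$ and is a product near its boundary. The following hold for all large $\lambda$.
\begin{enumerate}
\item[(i)] The metric $g_\lambda$ on $(F_Z,\pi^*H^2(Z;\Z))$ is $A$-large.
\item[(ii)] Suppose that $F$ is connected and $H^1(F;\Q)=0$. Suppose also that $H^2(F;\Q)$ is zero, or is spanned by the Euler class of an equivariant circle bundle with an invariant connection whose curvature has comass less than $2\pi/A$. Then $g_\lambda$ is $A$-large on $F_Z$.
\item[(iii)] If $G$ is trivial and the metric on $(F,\Lambda)$ is $A$-large, then $g_\lambda$ is $A$-large for the subgroup of $H^2(F\times Z;\Z)$ generated by $\Lambda$ and $H^2(Z;\Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By O'Neill's formulas, $R_{g_\lambda}=R_F+O(\lambda^{-2})$. Also $\sys_2(Z,\lambda^2g_Z)\to\infty$. So (i) and (iii) follow from \eqref{lip.eq}.

For (ii) we may assume that $Z$ is connected. The Serre spectral sequence shows that $H^2(F_Z;\Q)$ is spanned by $\pi^*H^2(Z;\Q)$ and, in the second case, the Euler class of the associated circle bundle over $F_Z$. That bundle has a connection restricting to the given one on each fiber. As $\lambda\to\infty$, the $g_\lambda$-comass of its curvature tends to the fiberwise comass, which is less than $2\pi/A$. The periods of the curvature lie in $2\pi\Z$, so (ii) follows from (i).
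\end{proof}

\section{Scalar curvature and the systole for four-manifolds}\label{four.sec}

We now construct the basic pieces and prove Theorem \ref{four.thm}. Let $a,b\geq2$ be coprime. The torus $T=T^2$ acts on the weighted projective plane $\PP(1,a,b)$ by rotating the last two coordinates of $[z_0:z_1:z_2]$. Let $X_{a,b}$ be the complement of small invariant neighborhoods of the three coordinate points. Its boundary consists of a sphere $S^3$ and two lens spaces, with fundamental groups $\Z/a$ and $\Z/b$.

\begin{lemma}\label{block.lem}
Suppose $\max\{a,b\}\leq7\min\{a,b\}$. Then $X_{a,b}$ has a $T$-invariant metric with $R>1$ that is a product near the boundary, and whose boundary components have constant curvature $1$. Moreover, $X_{a,b}$ is simply connected, and $H^2(X_{a,b};\Z)$ is generated by the Euler class of an equivariant circle bundle. This bundle has an invariant connection whose curvature has comass at most $8/\min\{a,b\}$.
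\end{lemma}

\begin{proof}
Say $a<b$. Let $(S^3,h)\subset\C^2$ be the unit sphere. The complement of the smooth point $[1:0:0]$ in $\PP(1,a,b)$ is the orbifold
\[
Q=(S^3\times\C)/S^1,\qquad t\cdot(z_1,z_2,z_0)=(t^az_1,t^bz_2,tz_0).
\]
Give $Q$ the quotient of the product metric. Let $\xi$ be the vector field generating the action on $S^3$. The product has nonnegative sectional curvature, and each horizontal space contains the plane $\xi^\perp\subset TS^3$, of curvature $1$. O'Neill's formula therefore gives $R_Q\geq2$.

The action is free off two circles. These have codimension four, so their complement in $S^3\times\C$ is $2$-connected. It is a circle bundle over the regular part $Q_{\rm reg}$. Hence $Q_{\rm reg}$ is simply connected, and the Euler class generates $H^2(Q_{\rm reg};\Z)$.

Let $\eta$ be the standard contact form on $S^3$, so that $|\eta|=1$ and $d\eta$ has comass $2$. Put $w=\eta(\xi)=a|z_1|^2+b|z_2|^2$. Then $w\geq a$ and $|dw|\leq b-a$. The pullback of $\theta=\eta/w$ to $S^3\times\C$ is a $T$-invariant connection form. Its curvature
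\[
d\theta=w^{-1}d\eta-w^{-2}\,dw\wedge\eta
\]
has comass at most $2/a+(b-a)/a^2\leq 8/a$, and the same bound holds for the induced form on $Q_{\rm reg}$.

It remains to make the three ends cylindrical without increasing this comass. On $\{r=|z_0|>0\}\cong(0,\infty)\times S^3$, the metric of $Q$ is
\[
dr^2+h-\frac{\xi^\flat\otimes\xi^\flat}{|\xi|^2+r^2}.
\]
Cutting off the last term at large $r$ increases the metric, keeps $R>1$, and produces an exact round cylinder, which we truncate.

At each of the two singular points, apply Lemma \ref{gl.lem} equivariantly in a uniformizing chart. We obtain a product end whose cross-section $h_0$ is a small geodesic sphere, so that $\epsilon^{-2}h_0$ is $C^2$-close to the unit round metric. Join $h_0$ linearly to the round metric of radius $2\epsilon$, and then increase the radius to $1$. All metrics on this path are invariant, have $R>1$, and dominate $h_0$. Attach the corresponding collar.

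The result is a metric on $X_{a,b}$ together with a smooth, equivariant, $1$-Lipschitz homotopy equivalence $X_{a,b}\to Q_{\rm reg}$. We pull back the bundle and its connection by this map.
\end{proof}

We will always cap the boundary sphere of $X_{a,b}$ with a rotationally symmetric ball $B^4$ that has $R>1$ and is a product near its boundary. The lens spaces will be treated in two ways. In the first, they are glued to one another.

Let $S$ be $S^4$ or $\CP^2$ with its standard $T$-action. Its orbit space is a polygon with two or three sides. The isotropy circles over the sides correspond to the primitive vectors $e_1,e_2\in\Z^2$ for $S^4$, and $e_1,e_2,e_1+e_2$ for $\CP^2$. For a primitive $u\in\Z^2$, with corresponding circle $S^1_u\subset T$, let $V=T\times_{S^1_u}D^2$. This is a solid torus with boundary $T$ and meridian $u$. Choose an invariant neighborhood $T\times D^2$ of a free orbit in $S$, and put
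\[
\mathcal W_u=(S\times[0,1])\cup_{T\times D^2\times\{1\}}(V\times D^2).
\]
This is an equivariant bordism from $S$ to
\[
S_u=(S\setminus T\times D^2)\cup(V\times S^1).
\]
The orbit space of $S_u$ is an annulus, whose outer boundary is that of the polygon and whose inner boundary has isotropy $S^1_u$. We take
\begin{equation}\label{u.eq}
u=(j,j+1)\ \text{ for }S^4,\qquad u=(j,2j+1)\ \text{ for }\CP^2.
\end{equation}

\begin{proposition}\label{family.prop}
Given $A$, choose $j\geq2$ with $\pi j/4>A$. Then for every principal $T$-bundle over a closed manifold $Z$, the associated bundle $(S_u)_Z$ is $A$-large. In particular, $S_u$ is $A$-large.
\end{proposition}

\begin{proof}
Cut the annulus along disjoint arcs joining the inner circle to the midpoints of the outer sides. There is one piece for each vertex of the polygon. If $v,v'$ are the vectors of the sides at that vertex, they form a basis of $\Z^2$. After changing their signs, $u=av+bv'$, where $a=|\det(u,v')|$ and $b=|\det(u,v)|$ are coprime. By \eqref{u.eq}, both belong to $\{j,j+1,2j+1\}$, so Lemma \ref{block.lem} applies.

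In the basis $v,v'$, the piece is the weighted orbit space of $X_{a,b}\cup B^4$. Indeed, the loci $z_1=0$, $z_2=0$ and $z_0=0$ are fixed by the circles $e_1$, $e_2$ and $(a,b)$, respectively.

Over an arc joining the inner circle to the side $v$, both adjacent pieces have as boundary a lens space of curvature $1$ with isotropy circles $u$ and $v$. Each is equivariantly isometric to $[0,\pi/2]\times T$, with these circles collapsed at the two ends and with the metric
\[
ds^2+\sin^2s\,\sigma_u^2+\cos^2s\,\sigma_v^2 .
\]
Here $\sigma_u,\sigma_v$ are the invariant forms dual to the $2\pi$-periodic generators of the two circles. So the pieces can be glued by equivariant isometries. The resulting $T$-manifold has the same weighted orbit space as $S_u$, and is therefore equivariantly diffeomorphic to it \cite{OR}.

It follows that $(S_u)_Z$ is glued from bundles with fibers $X_{a,b}$ and $B^4$. Use the same principal connection and the same large $\lambda$ on all of them, so that the gluing maps are isometries. Since $8/j<2\pi/A$, each piece is $A$-large by Lemmas \ref{block.lem} and \ref{bundle.lem}(ii). Lemma \ref{neck.lem} completes the proof.
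\end{proof}

\begin{proof}[Proof of Theorem \ref{four.thm}]
Connected sum is a surgery of codimension four, over whose trace all two-dimensional classes extend. By Lemma \ref{surg.lem} it suffices to treat $S^2\times S^2$ and $\CP^2$.

\smallskip
\emph{The case of $S^2\times S^2$.} Take $S=S^4$. The solid torus $V$ is built from its boundary by attaching a $2$-handle and a $3$-handle. So $\mathcal W_u$ consists of a $2$-handle and a $3$-handle attached to $S^4\times[0,1]$. The level $N$ between them is obtained from $S^4$ by surgery on a circle, and is thus one of the two $S^2$-bundles over $S^2$.

Relative to the invariant framing of $T\times D^2$, the spin structure of $S^4$ is a homomorphism $\varepsilon:\Z^2\to\Z/2$. It extends across the collapse of a primitive circle $v$ exactly when $\varepsilon(v)=1$. Thus $\varepsilon(e_1)=\varepsilon(e_2)=1$, and so $\varepsilon(u)=1$ for $u=(j,j+1)$. Hence $\mathcal W_u$ is spin and $N=S^2\times S^2$.

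Turning the $3$-handle upside down, we see that $N$ is obtained from $S_u$ by surgery on a circle. The attaching sphere of the $3$-handle is obtained by compressing an orbit $T\times\{x\}$, $x\in\partial D^2$, and is homologous to that orbit in $N$. The orbit bounds a solid torus in $S^4\setminus\operatorname{int}(T\times D^2)$, lying over an arc that runs to a side of the polygon. So the attaching sphere is null-homologous, and every class in $H^2(N;\Z)$ extends over the trace of this surgery. By Proposition \ref{family.prop} and Lemma \ref{surg.lem}, $N$ is $A$-large.

\smallskip
\emph{The case of $\CP^2$.} The equation $1+p^2+q^2=3pq$ has the coprime solutions $(p,q)=(2,5),(5,13),(13,34),\dots$, which satisfy $p^2<q^2<7p^2$. For each of them, $\PP(1,p^2,q^2)$ has a $\Q$-Gorenstein smoothing to $\CP^2$ \cite{Man,HP}. Consequently
\[
\CP^2\cong X_{p^2,q^2}\cup B^4\cup B_1\cup B_2,
\]
where $B_1,B_2$ are the Milnor fibers of the two singular points. These are rational homology balls. The interior of each carries a Ricci-flat ALE metric $g_i$, a free finite quotient of a Gibbons--Hawking metric \cite{Su}. On the end, $g_i$ differs from the flat cone by $O(r^{-4})$, with the corresponding decay of derivatives.

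Choose a positive smooth function $\phi_0$ equal to $1/r$ for large $r$. Then $\Delta\phi_0=-r^{-3}+O(r^{-7})$ is negative outside a compact set. Choose a compactly supported $\psi\geq0$ with $\psi>\Delta\phi_0$ everywhere, and let $\phi_1\geq0$ be the decaying solution of $-\Delta\phi_1=\psi$. Then $\phi_1=O(r^{-2})$, again with derivatives. The function $\phi=\phi_0+\phi_1$ is strictly superharmonic, so $\phi^2g_i$ has positive scalar curvature. On the end this metric converges smoothly to the cylinder over a lens space of curvature $1$. Make it exactly cylindrical far out, truncate, and apply $(*)$. This gives a metric on $B_i$ with $R>1$, a product near its round boundary. It is $A$-large for every $A$, since $H_2(B_i;\Q)=0$.

Diffeomorphic lens spaces of curvature $1$ are isometric, and every diffeomorphism between them is isotopic to an isometry \cite{Bon}. So we may assume that the gluing maps are isometries. By Lemma \ref{block.lem}, $X_{p^2,q^2}$ is $A$-large once $\pi p^2/4>A$. Now apply Lemma \ref{neck.lem}.
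\end{proof}

\section{Bordism classes with large systole}\label{bord.sec}

To pass to higher dimensions, we show that almost all of the relevant bordism classes have representatives with large systole. Put $K_b=(\CP^\infty)^b$, and let $G$ be $\Spin$, $\Spinc$ or $\SO$. A closed $G$-manifold $M$ with a map to a space $K$ has a distinguished subgroup $\Lambda\subset H^2(M;\Z)$. It is generated by the classes pulled back from $K$ and, when $G=\Spinc$, the first Chern class $c$ of the determinant line bundle.

We call a class in $\Omega^G_d(K)$ \emph{large} if for every $A$ it has a representative for which $(M,\Lambda)$ is $A$-large. The large classes form a subgroup. By Lemma \ref{bundle.lem}(iii), the product of a large class with an arbitrary class is large. By Theorem \ref{four.thm}, every class represented by $\CP^2$ or $S^2\times S^2$ is large.

We first relate the spin and spin$^c$ theories. Because $\CP^\infty$ is the Thom space of the universal line bundle, there is a splitting
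\begin{equation}\label{split.eq}
\Omega^{\Spin}_{d+2}(\CP^\infty\times K_b)\cong\Omega^{\Spin}_{d+2}(K_b)\oplus\Omega^{\Spinc}_{d}(K_b).
\end{equation}
The first component forgets the class $x$ pulled back from $\CP^\infty$. The second, denoted by $\partial$, passes to a submanifold dual to $x$, with $c=x$.

The second summand is included as follows. Given $Y$ with determinant line bundle $\mathcal L$, let $\sigma Y$ be the unit sphere bundle of $\mathcal L\oplus\R$, with $x$ dual to the section of north poles. A spin$^c$ structure on $Y$ is a spin structure on $TY\oplus\mathcal L$. So $\sigma Y$ is spin, it bounds a disc bundle once $x$ is forgotten, and $\partial\sigma Y=Y$.

\begin{lemma}\label{sphere.lem}
If $z\in\Omega_d^{\Spinc}(K_b)$ is large, then so is $\sigma z$.
\end{lemma}

\begin{proof}
Let $(Y,g_Y)$ be an $A$-large representative. The manifold $\sigma Y$ is the union of two disc bundles. The class $x$ restricts to the pullback of $c$ on one of them and to zero on the other. Let $\theta$ be a connection form on the circle bundle of $\mathcal L$, with curvature $\Theta$. Give both disc bundles the metric
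\[
g_Y+dr^2+f(r)^2\theta^2 .
\]
Here $f$ is concave and odd near $0$, has $f'(0)=1$, and equals a small constant $\epsilon$ near the boundary. The scalar curvature is $R_Y-2f''/f-\frac14f^2|\Theta|^2$, which exceeds $1$ for small $\epsilon$. The projections to $Y$ are $1$-Lipschitz, so both pieces are $A$-large by \eqref{lip.eq}. Apply Lemma \ref{neck.lem}.
\end{proof}

Proposition \ref{family.prop} enters through the next lemma. Let $Z$ be a closed spin$^c$ manifold with determinant line bundle $\mathcal L$, and put $\ell=c_1(\mathcal L)$. Let
\[
P(Z)=\PP(\mathcal L^{-1}\oplus\C^2)
\]
be the bundle of lines, and let $x=c_1(\mathcal O(1))$. The vertical tangent bundle has first Chern class $3x-\ell$. Twist its complex spin$^c$ structure by $\mathcal O(-1)$, and combine the result with the structure on $Z$. This makes $P(Z)$ a spin$^c$ manifold with $c=(3x-\ell)-2x+\ell=x$.

\begin{lemma}\label{proj.lem}
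The class $[P(Z)]\in\Omega_*^{\Spinc}$ is large.
\end{lemma}

\begin{proof}
We have $P(Z)=(\CP^2)_Z$ for a principal $T$-bundle over $Z$, and the vertical spin$^c$ structure comes from a $T$-equivariant one on $\CP^2$. This equivariant structure extends over $\mathcal W_u$. To see this, note that the tangent bundle of $V\times D^2$ is the sum of an equivariant complex line bundle and a trivial bundle, so it has an equivariant spin$^c$ structure. On the attaching region $T\times D^2$ the action is free, so such structures correspond to structures over the quotient $D^2$, and any two are isomorphic.

Thus $(\mathcal W_u)_Z$ is a spin$^c$ bordism from $P(Z)$ to $(S_u)_Z$. The latter is $A$-large for large $j$, by Proposition \ref{family.prop}.
\end{proof}

For $z=[M]\in\Omega_d^{\Spinc}$, consider the polynomial
\[
f_z(m)=\langle\hat A(M)\,e^{mc},[M]\rangle .
\]
It is additive and multiplicative in $z$, and vanishes for odd $d$. For $d=2k$ it satisfies $f_z(-m)=(-1)^kf_z(m)$. By the index theorem it takes integer values on $\frac12+\Z$.

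We will use two theorems of Stolz. For a CW complex $K$, let $\mathcal T_*(K)\subset\Omega^{\Spin}_*(K)$ be the subgroup of classes $[E\to N\to K]$, where $E\to N$ is an $\HP^2$-bundle with isometric structure group.
\begin{enumerate}
\item[(S1)] The kernel of the Atiyah--Bott--Shapiro map $\Omega^{\Spin}_*\to ko_*$ is $\mathcal T_*(\mathrm{pt})$ \cite{Sto92}.
\item[(S2)] After localization at $2$, the kernel of $\Omega^{\Spin}_*(K)\to ko_*(K)$ is $\mathcal T_*(K)$ \cite{Sto94}; see also \cite{RS}.
\end{enumerate}

\begin{lemma}\label{kernel.lem}
If $z\in\Omega_d^{\Spinc}$ and $f_z=0$, then $z$ is large.
\end{lemma}

\begin{proof}
Write $\sigma z=[N,x]\in\widetilde\Omega^{\Spin}_{d+2}(\CP^\infty)$, and put $F(m)=\langle\hat A(N)e^{mx},[N]\rangle$. Since $z=\partial\sigma z$, we have
\[
F(m+\tfrac12)-F(m-\tfrac12)=f_z(m)=0 .
\]
Also $F(0)=0$, because $N$ bounds. So $F=0$, which says that the image of $\sigma z$ in $\widetilde{ko}_{d+2}(\CP^\infty)$ vanishes rationally.

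That group is torsion-free. Indeed, each $\CP^{2i}/\CP^{2i-2}$ is an even suspension of the cone $C\eta$ on the Hopf map, and $ko\wedge C\eta\simeq ku$ by Wood's theorem. Induction on $i$ shows that $\widetilde{ko}_*(\CP^{2i})$ is torsion-free and concentrated in even degrees. Hence $\sigma z$ maps to zero in $ko$-homology. By (S2), an odd multiple of $\sigma z$ lies in $\mathcal T_*(\CP^\infty)$.

After inverting $2$, the Atiyah--Hirzebruch spectral sequences of $\CP^\infty$ for spin bordism and for $ko$ collapse, since they are concentrated in even degrees. So there are bordism classes $\beta_i$ that form a basis for both theories over their coefficient rings with $2$ inverted. Expanding in this basis and clearing powers of $2$, we get $2^r\sigma z=\sum_i y_i\beta_i$, with each $y_i$ in the kernel of $\Omega_*^{\Spin}\to ko_*$. By (S1), $2^r\sigma z\in\mathcal T_*(\CP^\infty)$.

It follows that $\sigma z\in\mathcal T_*(\CP^\infty)$. Applying $\partial$, we represent $z$ by an $\HP^2$-bundle on which $c$ is pulled back from the base. This is $A$-large for every $A$, by Lemma \ref{bundle.lem}(i).
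\end{proof}

\begin{lemma}\label{point.lem}
Every class in $\Omega_d^{\Spinc}$ with $d\geq3$ is large.
\end{lemma}

\begin{proof}
By Lemma \ref{kernel.lem}, it suffices to take $d=2k\geq4$ and to find, for each $M^d$, a large class with the same polynomial as $M$.

Let $\mathcal L$ be the determinant line bundle of $M$, and let $Z$ be the zero set of a transverse section of $\mathcal L\oplus\mathcal L$. This bundle is spin, so $Z$ is spin$^c$ with determinant $\mathcal L|_Z$. Moreover,
\begin{align*}
f_Z(m)&=\big\langle\hat A(M)\,(2\sinh(c/2))^2e^{mc},[M]\big\rangle\\
&=f_M(m+1)-2f_M(m)+f_M(m-1).
\end{align*}
On $P(Z)$, the projection $\mathcal O(-1)\to\C^2$ is a section of $\mathcal O(1)\oplus\mathcal O(1)$. It vanishes transversely along $\PP(\mathcal L^{-1})\cong Z$, where $\mathcal O(1)$ restricts to $\mathcal L$. The same computation therefore shows that $f_{P(Z)}$ has second difference $f_Z$.

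So $f_M-f_{P(Z)}$ has degree at most one. By parity and integrality, it is an integer multiple of $1$ when $k$ is even, and of $2m$ when $k$ is odd.

Let $x$ now denote the hyperplane class of $\CP^2$. For odd $i$, the structure on $\CP^2$ with $c=ix$ has polynomial $i^2m^2/2-1/8$. Hence the large class
\[
E=[\CP^2,3x]-9[\CP^2,x]
\]
has $f_E=1$. The sphere $S^2$ with its complex spin$^c$ structure has polynomial $2m$. Since $k\geq2$, the class $E^{k/2}$ for even $k$, or $E^{(k-1)/2}\cdot[S^2]$ for odd $k$, is large. Adding a suitable multiple of it to $[P(Z)]$, which is large by Lemma \ref{proj.lem}, gives the required class.
\end{proof}

\begin{proposition}\label{bord.prop}
For $d\geq3$ and $b\geq0$, every class in $\Omega_d^{\Spinc}(K_b)$, in $\Omega_d^{\SO}(K_b)$, and in the reduced group $\widetilde\Omega_d^{\Spin}(K_b)$ is large.
\end{proposition}

\begin{proof}
We first give $\CP^i$, for $i\geq2$, a spin$^c$ structure for which its inclusion in $\CP^\infty$ represents a large class. For even $i$, take the structure with $c=x$. By Lemma \ref{point.lem} it is bordant to $A$-large manifolds, and we map these to $\CP^\infty$ by their classes $c$. For odd $i$, take the spin structure. By \eqref{split.eq},
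\[
[\CP^i,x]=[\CP^i,0]+\sigma z,\qquad z\in\Omega^{\Spinc}_{2i-2}.
\]
The first term is large because $\CP^i$ has positive scalar curvature and $\Lambda=0$. The second is large by Lemmas \ref{point.lem} and \ref{sphere.lem}.

The products $\CP^{i_1}\times\dots\times\CP^{i_b}$ represent a basis of $H_*(K_b;\Z)$. By the Atiyah--Hirzebruch spectral sequence, for $G=\Spinc$ or $\SO$ the group $\Omega_d^G(K_b)$ is therefore generated by products
\[
y\times\CP^{i_1}\times\dots\times\CP^{i_b},\qquad y\in\Omega^G_*.
\]
Such a product is large if some $i_s\geq2$, by the previous paragraph. It is also large if $\dim y\geq3$ and $G=\Spinc$, by Lemma \ref{point.lem}. The same holds if $\dim y>0$ and $G=\SO$, because every oriented bordism class of positive dimension has a representative of positive scalar curvature \cite{GL}. Recall that $\Omega_1^{\Spinc}=0$ and that $\Omega_2^{\Spinc}$ is generated by $S^2$. Since $d\geq3$, each remaining generator is a multiple of a product of at least two copies of $S^2$, and is large by Theorem \ref{four.thm}.

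Finally, repeated use of \eqref{split.eq} shows that $\widetilde\Omega_d^{\Spin}(K_b)$ is generated by classes $\sigma z$ with $z\in\Omega_{d-2}^{\Spinc}(K_{b'})$ and $b'<b$. For $d\geq5$ these are large by Lemma \ref{sphere.lem}. For $d=3$ we have $z=0$. For $d=4$, the class $z$ is represented by two-spheres, so $\sigma z$ is represented by spin $S^2$-bundles over $S^2$. These are copies of $S^2\times S^2$.
\end{proof}

\section{Scalar curvature and the systole in dimensions five and higher}\label{high.sec}

We can now prove Theorem \ref{main.thm}, and with it Theorem \ref{sc.thm}. We use the following standard consequence of surgery and handle cancellation \cite{GL,Kr,EF}. Let $B=BG\times K$, where $K$ has finite skeleta, and let $M_0\neq\varnothing$ and $M$ represent the same class in $\Omega_n^G(K)$, with $n\geq5$. Suppose that the structure map $M\to B$ is $2$-connected, that is, bijective on $\pi_0$ and $\pi_1$ and surjective on $\pi_2$. Then $M$ is obtained from $M_0$ by surgeries of codimension at least three, over whose traces the structure maps extend. By Lemma \ref{surg.lem},
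\begin{equation}\label{transfer.eq}
\text{if $(M_0,\Lambda)$ is $A$-large, then so is $(M,\Lambda)$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{main.thm}]
Let $\pi_1(M)=\Z^k$, and let $\alpha=(\alpha_1,\dots,\alpha_k):M\to T^k$ induce an isomorphism on $\pi_1$. Let $\mathcal S\subset H_2(M;\Z)$ be the image of $\pi_2(M)$. By Hopf's theorem, $H_2(M;\Z)\cong\mathcal S\oplus H_2(T^k;\Z)$. Since $H_1(M;\Z)$ is free, we may regard two-dimensional classes, including $w_2$, as homomorphisms on $H_2(M;\Z)$.

Choose $x_1,\dots,x_r\in H^2(M;\Z)$ restricting to a basis of $\operatorname{Hom}(\mathcal S,\Z)$. Together with $\alpha^*H^2(T^k;\Z)$, they generate $H^2(M;\Z)$. By hypothesis, either $w_2=0$ or $w_2|_{\mathcal S}\neq0$. There are three cases.
\begin{enumerate}
\item If $w_2=0$, take $G=\Spin$ and $b=r$.
\item If $w_2$ is nonzero on the torsion of $\mathcal S$, take $G=\SO$ and $b=r$.
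\item Otherwise, $w_2$ has an integral lift whose restriction to $\mathcal S$ is primitive, and we choose this lift as $x_r$. Take $G=\Spinc$, with $c=x_r$, and $b=r-1$.
\end{enumerate}
Map $M$ to $K=T^k\times K_b$ by $(\alpha,x_1,\dots,x_b)$. In each case $M\to BG\times K$ is $2$-connected and $\Lambda=H^2(M;\Z)$.

The torus splits stably as a wedge of spheres, so
\begin{equation}\label{decomp.eq}
[M]=\sum_{J\subset\{1,\dots,k\}}[T^J]\times z_J,\qquad z_J\in\Omega^G_{n-|J|}(K_b),
\end{equation}
where the $T^J$ are the coordinate subtori with their invariant framings. Let $A>0$ be arbitrary in case (a), and let $0<A<8\pi$ in case (b). We claim that each $z_J$ has an $A$-large representative.

Suppose first that $G=\Spin$, and let $z_J^0\in\Omega_*^{\Spin}$ be obtained from $z_J$ by forgetting the map to $K_b$. Since $M$ has positive scalar curvature, its class in $KO_n(T^k)$ vanishes \cite{Ros}. The $[T^J]$ form a basis of $KO_*(T^k)$ over $KO_*$, so each $z_J^0$ maps to zero in $ko_*$. By (S1), $z_J^0$ is represented by an $\HP^2$-bundle, and is therefore large. Subtracting it, we may assume in the proof of the claim that $z_J$ lies in the reduced group.

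Put $d=n-|J|$ and $\alpha_J=\prod_{i\in J}\alpha_i$. If $d\geq3$, the claim is Proposition \ref{bord.prop}. If $d=1$, the group in question is zero. If $d=0$, then $z_J$ is, up to sign, the degree of $M\to T^J$. This vanishes by hypothesis in case (a), and by the theorem of Schoen and Yau \cite{SY} in case (b).

If $d=2$, the group is generated by two-spheres, and $z_J$ is determined by the numbers
\[
\langle y,z_J\rangle=\pm\langle\alpha_J\cup y,[M]\rangle,\qquad y\in\{x_1,\dots,x_r\}.
\]
In case (a) these vanish, so $z_J=0$. In case (b), give the spheres round metrics of area strictly between $A$ and $8\pi$. These metrics have $R>1$ and are $A$-large. This proves the claim.

By \eqref{decomp.eq} and Lemma \ref{bundle.lem}(iii), the class $[M]$ has an $A$-large representative $M_0$. Adding a round sphere if necessary, we may assume that $M_0$ is nonempty. By \eqref{transfer.eq}, $M$ has a metric with $R>1$ and $\sys_2>A$. This proves (a), and the inequality $\kappa(M)\geq8\pi$ in (b).

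For the reverse inequality in (b), we recall the argument of \cite{SY,Zhu}. Let $R_g\geq1$. After relabeling, there is a class $y\in H^2(M;\Z)$ with
\[
\langle\alpha_1\cup\dots\cup\alpha_{n-2}\cup y,[M]\rangle\neq0 .
\]
Set $\Sigma_n=M$ and $\rho_n=1$. Given $(\Sigma_i,\rho_i)$ with $i\geq3$, minimize the $\rho_i$-weighted area in $\Sigma_i$ in the class dual to $\alpha_{i-2}$. Since $n\leq7$, the minimizer is smooth. Let $\Sigma_{i-1}$ be a component on which $\alpha_1\cup\dots\cup\alpha_{i-3}\cup y$ is nonzero. Put $\rho_{i-1}=\rho_i\varphi$, where $\varphi>0$ is a first eigenfunction of its weighted stability operator. Stability and the Gauss equation preserve the inequality
\[
R_{\Sigma_i}-2\Delta\log\rho_i-|\nabla\log\rho_i|^2\geq1
\]
at each step. Integrating over the connected surface $\Sigma_2$ gives $|\Sigma_2|\leq4\pi\chi(\Sigma_2)\leq8\pi$. Since $\langle y,[\Sigma_2]\rangle\neq0$, we conclude that $\sys_2(M,g)\leq8\pi$.
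\end{proof}

\begin{proof}[Proof of Theorem \ref{sc.thm}]
A simply connected manifold is its own universal cover and has $H^1=0$. So Theorem \ref{main.thm}(a) applies.
\end{proof}

\end{document}
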